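# Metastability of area-preserving maps: diffusion on a tree of invariant curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the slow motion of an arbitrary area-preserving diffeomorphism of a closed oriented surface under small noise of diffusion type. No integrability, hyperbolicity or mixing is assumed, so chaotic seas and infinitely many elliptic islands may coexist. On the time scale $\epsilon^{-2}$, and from every initial point, the perturbed map reduces to a diffusion on a canonical space of metastable wells. When the periodic points have zero area, this space is a tree up to finitely many loops, and almost every point of its edges is a periodic cycle of rectifiable Jordan curves. We deduce stochastic stability in total variation, a Kramers formula for the escape time from an island, and zero-noise limits for the diffusion coefficient of the standard map at every parameter.

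**Keywords:** Metastability, Random perturbations, Resolvent approach, Averaging principle, Standard map

## 1. Introduction

A weakly perturbed system is metastable when it forgets most of its initial condition quickly and the rest of it very slowly. To describe such a system, one has to find what is remembered and identify the Markov process by which this memory is lost.

For random perturbations of dynamical systems, two situations are well understood. An integrable flow in the plane remembers the invariant curve on which it started. A system made of finitely many attracting or strongly mixing pieces remembers the piece. Many conservative systems are of neither kind. The phase space of the standard map, for instance, can contain Cantor families of invariant circles, chaotic regions between them, and islands around islands.

In this paper we solve the problem, on the slowest time scale, for all area-preserving diffeomorphisms of closed oriented surfaces. The solution needs no knowledge of the ergodic components of the map.

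### 1.1. Metastability and averaging for Markov processes

Beltrán and Landim [BL] define metastability as the convergence of an *order process*, which records the well currently occupied, to a finite Markov chain. Landim, Marcondes and Seo [LMS] proved that this is equivalent to the uniform convergence, on each well, of the solutions of a resolvent equation.

The averaging principle of Freidlin and Wentzell [FW, Chapter 8] is a result of the same type with a continuum of wells. A planar Hamiltonian flow with small noise converges to a diffusion on the Reeb graph of the Hamiltonian. Dolgopyat and Koralov [DK] extended this to area-preserving flows on surfaces, where each ergodic component of positive area becomes a vertex at which the limit spends positive time. Barret and von Renesse [BvR] and Barret and Raimond [BR] developed an approach by Dirichlet forms. It starts from a given continuous parametrisation of the ergodic components, and its delicate step is to prove, in each example, that the limiting form is regular. Freidlin [F] has formulated the general programme of describing long-time behaviour as a motion on invariant measures.

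These averaging theorems use an explicit description of the unperturbed dynamics. On a surface, such a description is lost as soon as the Hamiltonian depends periodically on time.

### 1.2. Metastability of randomly perturbed maps

Metastable expanding maps of the interval were studied by spectral methods in [GHW, DW, BV]. Marcondes and Vaienti [MV] brought the resolvent approach to this setting. They consider finitely many strongly mixing components, stress convergence from every initial point of a well, and ask for extensions to higher dimensions and beyond uniform expansion. Their paper is our starting point.

For general conservative systems, the known results are mostly $L^2$ criteria. Invariant functions and eigenfunctions of class $H^1$ decide whether the dynamics accelerates diffusion. See [FP, BHN, CKRZ] for steady flows, [KSZ] for time-periodic flows and [FI] for maps. These criteria do not identify the reduced process or its state space.

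For a phase space with both islands and chaos, the available descriptions are heuristic or numerical. Meiss and Ott [MO] modelled the hierarchy of islands by a Markov tree. Karney, Rechester and White [KRW] found that accelerator islands make the diffusion coefficient of the noisy standard map grow like $\epsilon^{-2}$. Random walk and Markov models of trapping in islands are used in [AE, HM].

### 1.3. A resolvent approach without hyperbolicity

We define the wells as the common level sets of all continuous first integrals of class $H^1$, and we write $\Gamma$ for the space of wells. Our two main results are the following.

- The resolvent of the speeded-up chain converges in operator norm on bounded functions, and the order process converges from every initial point to a Feller diffusion on $\Gamma$ (Theorem 2.1).
- If the periodic points have zero area, then $\Gamma$ is a tree up to at most $g$ independent loops, where $g$ is the genus. Its edges are families of periodic Jordan curves, and the limit is a one-dimensional diffusion along them (Theorem 3.1).

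Thus a non-integrable map has an analogue of the Reeb graph, which may have infinitely many branches, and the averaging principle holds on it. A deterministic relative of $\Gamma$ is the decomposition into annuli of Franks and Handel [FH], which requires zero entropy.

The proof starts with an energy argument of the kind used in [FP, BHN], and then has three further steps. First, we prove that the limiting resolvent is continuous, by carrying a local truncation along its whole orbit. Second, we exclude exceptional initial points, by pulling a noisy trajectory back to a continuous path on the surface. Third, we show that two independent first integrals would force a set of periodic points of positive area.

We borrow several ideas. Combining a maximum principle with Lebesgue's oscillation lemma is classical in dimension two, and was used for steady divergence-free drifts in [SSSZ]. Lipschitz maps of rank one factor through trees [WY, EH]. Oscillation bounds imply Lusin's property (N) [MM]. Our treatment of level sets follows [Nt]. Diffusions on trees are studied in [Kg, AEW].

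### 1.4. Paper structure

Section 2 defines the model and states the reduction theorem. Section 3 describes the space of wells. Section 4 treats stochastic stability and escape times, and Section 5 the standard map. Section 6 contains final remarks, and all proofs are in Section 7.

### 1.5. Notation

Throughout, $M$ is a closed connected oriented Riemannian surface of genus $g$, with area $m$ normalised by $m(M)=1$. We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(m)$, and $H^1$ for the Sobolev space of $M$. The constants $C,c>0$ do not depend on $\epsilon\in(0,1]$.

A *loop* is a simple closed curve. A *dendrite*, or compact tree, is a locally connected metrisable continuum without loops. A *leaf* of a continuum is a point that is interior to no arc. Standard facts about continua can be found in [Nd].

## 2. Metastability of randomly perturbed area-preserving maps

We make two assumptions.

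**(A1)** The map $T:M\to M$ is a bi-Lipschitz homeomorphism preserving $m$.

**(A2)** The noise is generated by the operators
$$L_sF=\operatorname{div}(a_s\nabla F)+b_s\cdot\nabla F,\qquad s\in[0,1].$$
Here $a_s$ is symmetric and positive definite, and $a_s,b_s$ are smooth on $[0,1]\times M$.

The noise need not preserve area. In particular, $b_s$ can model weak friction.

### 2.1. Markov chain associated with the perturbed map

Given $X_n^\epsilon$, run the diffusion $(Z_s)_{0\le s\le1}$ with generator $\epsilon^2L_s$ from $Z_0=T(X^\epsilon_n)$, and set $X^\epsilon_{n+1}=Z_1$. Let $P_\epsilon$ be the transition operator of this chain. On a flat torus, $L_s=\frac12\Delta$ gives additive Gaussian noise:
$$X_{n+1}^\epsilon=T(X_n^\epsilon)+\epsilon\xi_n. \tag{2.1}$$

The model also contains the diffusion with generator $v(t,\cdot)\cdot\nabla+\frac{\epsilon^2}2\Delta$, observed at integer times, for any smooth divergence-free field $v$ of period one. If $\varphi_t$ is the flow of $v$, take $T=\varphi_1$ and let $L_s$ be the image of $\frac12\Delta$ under $\varphi_1\circ\varphi_s^{-1}$.

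### 2.2. Metastable wells

Consider the spaces of first integrals
$$\mathcal H=\{f\in H^1: f\circ T=f\},\qquad \mathcal C=\mathcal H\cap C(M).$$
Two points belong to the same *well* if every $f\in\mathcal C$ takes the same value at them. Let $\Gamma$ be the quotient space of wells, let $\Psi:M\to\Gamma$ be the projection, and put $\nu=\Psi_*m$.

The space $\Gamma$ depends only on $T$. It is a locally connected metrisable continuum, being a Hausdorff continuous image of $M$. We identify functions on $\Gamma$, and subsets of $\Gamma$, with their pull-backs to $M$. The algebra $\mathcal C$ is dense in $C(\Gamma)$ by the Stone–Weierstrass theorem.

Every orbit closure lies in a single well. Hence an ergodic component of positive area gives an atom of $\nu$.

### 2.3. Speeded-up and order processes

The speeded-up generator, its resolvent and the order process are
$$\mathcal L_\epsilon=\epsilon^{-2}(P_\epsilon-1),\qquad R^\lambda_\epsilon=(\lambda-\mathcal L_\epsilon)^{-1},\qquad Y_\epsilon(t)=\Psi\big(X^\epsilon_{\lfloor t/\epsilon^2\rfloor}\big).$$
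Put $a=\int_0^1a_s\,ds$ and $b=\int_0^1b_s\,ds$, and define
$$\mathcal D(u,v)=\int a\nabla u\cdot\nabla v\,dm,\qquad \mathcal E(u,v)=\mathcal D(u,v)-\int (b\cdot\nabla u)\,v\,dm .$$
The *reduced resolvent equation* for $F\in\mathcal H$ is
$$\lambda\langle F,\phi\rangle+\mathcal E(F,\phi)=\langle G,\phi\rangle\qquad\text{for all }\phi\in\mathcal H. \tag{2.2}$$

**Theorem 2.1.** *Assume (A1) and (A2).*

*(a) For $\lambda>0$ and bounded Borel $G$, equation (2.2) has a unique bounded solution $R^\lambda G$. It belongs to $\mathcal C$, and*
$$\lim_{\epsilon\to0}\ \sup_{|G|\le1}\ \sup_{x\in M}\big|R_\epsilon^\lambda G(x)-R^\lambda G(x)\big|=0 .$$

*(b) On $C(\Gamma)$, the operators $R^\lambda$ form the resolvent of a Feller process $Y$ with continuous paths. If $\Psi(X_0^\epsilon)\to y$, then $Y_\epsilon$ converges in law in $D(\mathbb R_+,\Gamma)$ to $Y$ started at $y$.*

*(c) Let $G$ be bounded and Borel, and let $\bar G$ be a bounded version of its conditional expectation given $\Psi$ under $m$. For every $t>0$,*
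$$\lim_{\epsilon\to0}\ \sup_{x\in M}\ \mathbf E_x\Big|\epsilon^2\sum_{n<t/\epsilon^2}(G-\bar G)(X_n^\epsilon)\Big|^2=0 .$$

We denote the generator of $Y$ by $\mathcal L$. Parts (a) and (b) are the conditions $\mathfrak R_{\mathcal L}$ and $\mathfrak C_{\mathcal L}$ of [LMS, MV], with $\Gamma$ in place of a finite set. No transition region has to be removed from $M$. Part (c) says that the chain equilibrates inside each well, even if that well contains many ergodic components of $T$.

## 3. The space of wells

If $T$ is the identity, then $\Gamma=M$. The next assumption excludes this kind of degeneracy.

**(A3)** The periodic points of $T$ form a set of zero area.

It holds for every real-analytic $T$ of infinite order, and whenever the fixed points of each iterate are isolated.

**Theorem 3.1.** *Assume (A1)–(A3).*

*(a) Any two first integrals $u,v\in\mathcal H$ satisfy $du\wedge dv=0$ almost everywhere.*

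*(b) All loops of $\Gamma$ lie in a finite connected graph whose first Betti number is at most $g$. In particular, if $M$ is the sphere, then $\Gamma$ is a dendrite.*

*(c) There is a nonatomic Borel measure $\ell$ on $\Gamma$ with the following properties. It gives no mass to the set of leaves, and it is positive and finite on every arc that contains no leaf of $\Gamma$. A function $f\in C(\Gamma)$ belongs to $\mathcal C$ if and only if it is absolutely continuous with respect to $\ell$ along every such arc, with derivative $f'\in L^2(\ell)$. In that case*
$$\Psi_*\big((a\nabla f\cdot\nabla f)\,m\big)=(f')^2\,\ell . \tag{3.1}$$

*(d) For $\ell$-almost every $z$, the well $\Psi^{-1}(z)$ is a finite union of disjoint rectifiable Jordan curves, cyclically permuted by $T$.*

We call $\ell$ the *resistance*. When $b=0$, the process $Y$ has Dirichlet form $\int(f')^2d\ell$ on $L^2(\nu)$. It is therefore the Brownian motion on $\Gamma$ with length $\ell$ and speed measure $\nu$. By (d), $\Gamma$ is a single point if $T$ has only countably many periodic rectifiable Jordan curves.

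Suppose that $T$ is the time-one map of a Morse Hamiltonian $H$ and satisfies (A3). Then $\Gamma$ is the Reeb graph of $H$, and (3.1) gives the classical formula
$$dH/d\ell=\oint (a\nabla H\cdot\nabla H)\,|\nabla H|^{-1}.$$

Non-integrable examples come from KAM theory. Let $T$ be smooth. Call an elliptic orbit of period $k$ *nondegenerate* if its multipliers are not roots of unity of order at most four and its first Birkhoff coefficient is nonzero. We use the KAM theorem with Whitney regularity [L, P] in the following form.

> Every neighbourhood of a point of such an orbit contains a smoothly embedded annulus $h(\mathbb T\times[0,1])$ surrounding that point. There is a closed set $S\subset[0,1]$ of positive measure, containing $0$ and $1$, such that the circles $h(\mathbb T\times\{y\})$, $y\in S$, are invariant and minimal under $T^k$.

On this annulus, $\operatorname{Leb}(S\cap[0,y])$ is a nonconstant Lipschitz first integral of $T^k$.

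**Proposition 3.2.** *Every nondegenerate elliptic periodic orbit is itself a well, and this well is a leaf of $\Gamma$.*

Generic elliptic orbits are accumulated by other elliptic orbits [Z]. A map with infinitely many nondegenerate ones has infinitely many leaves, so finite graphs do not suffice.

## 4. Stochastic stability and escape times

The kernel of $P_\epsilon$ is continuous and positive, so the chain has a unique invariant probability measure $\mu_\epsilon$. Let $\sigma_\epsilon^2(G)$ be the limit of $n^{-1}\operatorname{Var}\sum_{j<n}G(X^\epsilon_j)$ under $\mu_\epsilon$.

**Theorem 4.1.** *Assume (A1) and (A2).*

*(a) The measures $\mu_\epsilon$ converge in total variation to a measure $\mu$ equivalent to $m$, whose density is constant on wells. If $\operatorname{div}b=0$, then $\mu=m$.*

*(b) The generator $\mathcal L$ has compact resolvent, and $0$ is a simple eigenvalue. Consider a bounded open subset of $\mathbb C$ with no eigenvalue of $\mathcal L$ on its boundary. For small $\epsilon$, it contains as many eigenvalues of $\mathcal L_\epsilon$ as of $\mathcal L$, counted with multiplicity.*

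*(c) For bounded Borel $G$, let $\chi_\epsilon$ solve $-\mathcal L_\epsilon\chi_\epsilon=G-\mu_\epsilon(G)$ with $\mu_\epsilon(\chi_\epsilon)=0$. Then $\chi_\epsilon$ converges uniformly to a function $\chi\in\mathcal C$ satisfying*
$$\mathcal E(\chi,\phi)=\langle G-\mu(G),\phi\rangle\qquad\text{for all }\phi\in\mathcal H, \tag{4.1}$$
*and $\epsilon^2\sigma_\epsilon^2(G)\to2\mu(G\chi)$.*

On a tree these objects can be computed. Define the *potential* $V\in\mathcal H$, up to a constant, by
$$\mathcal D(V,\phi)=\int b\cdot\nabla\phi\,dm\qquad\text{for all }\phi\in\mathcal H .$$

A *branch* with root $q$ is a component $B$ of $\Gamma\setminus\{q\}$ whose closure contains no loop and is not all of $\Gamma$. Branches play the role of islands. For $y,z\in B$, let $[q,y]$ be the arc from $q$ to $y$, and let $B_z=\{w\in B:z\in[q,w]\}$ be the part of $B$ beyond $z$.

**Theorem 4.2.** *Assume (A1)–(A3). Then $V$ is continuous, and the following hold.*

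*(a) If $\Gamma$ has no loop, in particular if $M$ is the sphere, then $\mu$ is proportional to $e^{V}m$.*

*(b) Let $B$ be a branch with root $q$, and let $\tau=\min\{n:\Psi(X_n^\epsilon)\notin B\}$. Uniformly in $x\in\Psi^{-1}(B)$,*
$$\lim_{\epsilon\to0}\epsilon^2\,\mathbf E_x[\tau]=\int_{[q,\Psi(x)]}e^{-V(z)}\Big(\int_{B_z}e^V\,d\nu\Big)\,\ell(dz). \tag{4.2}$$
*Moreover, for $y\in B$,*
$$V(y)-V(q)=-\int_{[q,y]}\Big(\int_{B_z}\operatorname{div}b\;dm\Big)\,\ell(dz).$$

Without friction, (4.2) is the integral of the enclosed area against the resistance. The formula accounts for all secondary islands and chaotic layers inside $B$.

## 5. Example: the standard map

For $K\in\mathbb R$, put $\kappa(\theta,I)=\frac K{2\pi}\sin2\pi\theta$. On $\mathbb T^2$, consider
$$T(\theta,I)=(\theta+I+\kappa,\ I+\kappa)$$
with the Gaussian noise (2.1). The map is real-analytic and homotopic to a Dehn twist, so (A3) holds. All the preceding results apply for every $K$, and $\Gamma$ has at most one loop.

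Start the chain from $m$ and lift it to the cylinder $\mathbb T\times\mathbb R$. The diffusion coefficient of the action is
$$D_\epsilon=\lim_{n\to\infty}\frac{\mathbf E(I_n-I_0)^2}{2n}.$$
An *accelerator mode* is a periodic orbit on the torus whose lift has nonzero displacement in $I$.

**Theorem 5.1.** *Let $K\in\mathbb R$.*

*(a) If $\Gamma$ has a loop $\Gamma_0$, then $D_\epsilon/\epsilon^2\to1/\ell(\Gamma_0)\in(0,\infty)$. Otherwise $D_\epsilon/\epsilon^2\to\infty$. There is a loop when $|K|$ is small.*

*(b) We have*
$$\lim_{\epsilon\to0}\epsilon^2D_\epsilon=\sup_{\phi\in\mathcal H}\{2\langle\kappa,\phi\rangle-\mathcal D(\phi,\phi)\}<\infty .$$
*The limit is positive if $T$ has a nondegenerate elliptic accelerator mode.*

Part (a) identifies the diffusion across the KAM circles with their electrical conductance. Part (b) proves the scaling found in [KRW], for isotropic noise. Variational criteria of this kind for steady flows go back to [FP].

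## 6. Final remarks

By Theorem 4.1, there is no metastable time scale longer than $\epsilon^{-2}$. Shorter ones can exist inside a well, for instance because of a cantorus or an isolated invariant circle. Our theorems do not resolve them, and they give no rate of convergence.

We use that the noise is a nondegenerate diffusion. The bounded noise in the examples of [MV], and noise acting on the action alone, are not covered. We also leave open how the resistance $\ell(\Gamma_0)$ of the standard map vanishes as the last rotational circles break.

## 7. Proof of results

### 7.1. Preliminary estimates

We often use that the gradient of an $H^1$ function vanishes almost everywhere on each of its level sets.

Let $Q_{s,t}F(x)=\mathbf E[F(Z_t)\mid Z_s=x]$. Then $P_\epsilon F=(Q_{0,1}F)\circ T$, and $U(s)=Q_{s,t}F$ solves $\partial_sU=-\epsilon^2L_sU$. Put $\mathcal E_s(u,v)=-\langle L_su,v\rangle$, so that $\mathcal E=\int_0^1\mathcal E_s\,ds$. Fix $\lambda_0>0$ such that
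$$\mathcal E_s(u,u)+\lambda_0\|u\|_2^2\ge c\|u\|_{H^1}^2 . \tag{7.1}$$

The Gaussian upper bound [A], whose constants do not depend on the time regularity of the coefficients, gives
$$Q_{s,t}(x,y)\le \frac{C}{\epsilon^2(t-s)}\exp\Big(-\frac{c\,d(x,y)^2}{\epsilon^2(t-s)}\Big). \tag{7.2}$$
In particular, $\sup_x\mathbf P_x[d(X_1^\epsilon,Tx)>\delta]=o(\epsilon^2)$ for each $\delta>0$.

Differentiation shows that $y(s)=\int a_s\nabla U\cdot\nabla U\,dm$ satisfies $y'\ge-Cy$. With (7.1), this gives
$$\|Q_{s,t}\|_{H^1\to H^1}\le C. \tag{7.3}$$
For smooth $f$ we have $Q_{s,t}f-f=\epsilon^2\int_s^tQ_{s,r}L_rf\,dr$. By density, $Q_{s,t}f\to f$ as $\epsilon\to0$, uniformly in $s$ and $t$. This holds in $H^1$ if $f\in H^1$, and in the supremum norm if $f$ is continuous.

**Lemma 7.1.** *For $\lambda>0$ and bounded $G$, we have $\|R_\epsilon^\lambda G\|_\infty\le\epsilon^2\|G\|_\infty+C_\lambda\|G\|_2$.*

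*Proof.* Interpolate the chain by the diffusions $Z$, and let $\rho_t$ be the density at time $t>0$. The steps by $T$ preserve $y(t)=\|\rho_t\|_2^2$. Between these steps, (7.1) and Nash's inequality $\|\rho\|_2^4\le C\|\rho\|_{H^1}^2\|\rho\|_1^2$ give $y'\le\epsilon^2(Cy-cy^2)$. Hence $y(t)\le C(1+1/(\epsilon^2t))$, and
$$\|P_\epsilon^nG\|_\infty\le C\big(1+(n\epsilon^2)^{-1/2}\big)\|G\|_2\qquad(n\ge1).$$
Insert this in $R_\epsilon^\lambda=\epsilon^2\sum_{n\ge0}(1+\lambda\epsilon^2)^{-n-1}P_\epsilon^n$. ∎

### 7.2. Proof of Theorem 2.1

For $\lambda\ge\lambda_0$ and $G\in L^2$, the Lax–Milgram theorem gives a unique solution $R^\lambda G\in\mathcal H$ of (2.2). We first note that
$$\Lambda R^\Lambda f\to f\ \text{ in }H^1\text{ as }\Lambda\to\infty,\qquad f\in\mathcal H. \tag{7.4}$$
Indeed, $e=\Lambda R^\Lambda f-f$ satisfies $(\Lambda-\lambda_0)\|e\|_2^2+c\|e\|_{H^1}^2\le-\mathcal E(f,e)$. So $e$ is bounded in $H^1$ and tends to zero in $L^2$. It then tends to zero weakly in $H^1$, and the same inequality gives (7.4).

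**Lemma 7.2.** *Let $\lambda\ge\lambda_0$. Suppose that, along a sequence $\epsilon\to0$, the functions $G_\epsilon$ are uniformly bounded and converge weakly in $L^2$ to $G$. Then $R_\epsilon^\lambda G_\epsilon\to R^\lambda G$ in $L^2$. If $G_\epsilon=G\in\mathcal C$, the convergence holds in $H^1$.*

*Proof.* The functions $F_\epsilon=R^\lambda_\epsilon G_\epsilon$, $U_\epsilon(s)=Q_{s,1}F_\epsilon$ and $h_\epsilon=G_\epsilon-\lambda F_\epsilon$ are uniformly bounded. The resolvent equation reads
$$U_\epsilon(0)\circ T=F_\epsilon-\epsilon^2h_\epsilon . \tag{7.5}$$
We pair (7.5) with $\phi\in\mathcal H$, and we also take its squared norm. Since $T$ preserves $m$, this gives
$$\int_0^1\mathcal E_s(U_\epsilon,\phi)\,ds=\langle h_\epsilon,\phi\rangle,\qquad \int_0^1\mathcal E_s(U_\epsilon,U_\epsilon)\,ds=\langle h_\epsilon,F_\epsilon\rangle-\tfrac{\epsilon^2}2\|h_\epsilon\|_2^2 . \tag{7.6}$$
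Thus $U_\epsilon$ is bounded in $L^2(0,1;H^1)$. It follows that $\|U_\epsilon(s)-U_\epsilon(0)\|_{H^{-1}}\le C\epsilon^2$ for all $s$. By (7.3), $U_\epsilon(0)$ is bounded in $H^1$.

Pass to a subsequence along which $U_\epsilon(0)\to F\in H^1$ in $L^2$. Then $U_\epsilon\to F$ weakly in $L^2(0,1;H^1)$ and, by interpolation, strongly in $L^2(0,1;L^2)$. Also $F_\epsilon=U_\epsilon(1)\to F$ in $H^{-1}$, while (7.5) gives $F_\epsilon\to F\circ T$ in $L^2$. Hence $F\in\mathcal H$. The first identity in (7.6) shows that $F=R^\lambda G$, which proves the first assertion.

The second identity now gives
$$\int_0^1\mathcal E_s(U_\epsilon,U_\epsilon)\,ds\to\langle G-\lambda F,F\rangle=\mathcal E(F,F).$$
By (7.1), $U_\epsilon\to F$ strongly in $L^2(0,1;H^1)$. Average over $s$ the identity
$$U_\epsilon(0)-F=Q_{0,s}(U_\epsilon(s)-F)+(Q_{0,s}F-F)$$
to obtain $U_\epsilon(0)\to F$ in $H^1$. Composition with $T$ is bounded on $H^1$, so the second assertion follows from (7.5). ∎

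**Lemma 7.3.** *Let $F\in\mathcal H$ satisfy $\mathcal E(F,\phi)=\langle h,\phi\rangle$ for all $\phi\in\mathcal H$, where $h$ is bounded. Then $F\in\mathcal C$. For $x\in M$ and $0<r<R\le r_0$,*
$$\Big(\operatorname*{osc}_{B(x,r)}F\Big)^2\le\frac{C}{\log(R/r)}\int_{B(x,R)}|\nabla F|^2\,dm+CR^2, \tag{7.7}$$
*where $r_0$ and $C$ depend only on $M$, $a$, $b$ and $\|h\|_\infty$.*

*Proof.* Let $B=B(x,\rho)$, with $\rho\le r_0$, be a ball on whose boundary the trace of $F$ is absolutely continuous. Almost every radius has this property. Let $t$ be the maximum of the trace, and put $\alpha=m(B)$. For $k\ge t$, the function $w=(F-k)^+\mathbf 1_B$ is in $H^1$. We turn it into an invariant test function.

Set $B_n=T^{-n}B\setminus\bigcup_{0\le j<n}T^{-j}B$ and $A=\bigcup_{n\ge0}B_n$. The set $A$ is invariant modulo null sets, because $T^{-1}A\subset A$. Since $F$ is invariant,
$$w_n:=(F-k)^+\mathbf 1_{B_n}=\max_{j\le n}w\circ T^j-\max_{j<n}w\circ T^j\in H^1,$$
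where an empty maximum is zero. Moreover $\nabla w_n=\mathbf 1_{B_n\cap\{F>k\}}\nabla F$. The series $W=\sum_nw_n=(F-k)^+\mathbf 1_A$ therefore converges in $H^1$, and $W\in\mathcal H$.

Put $\sigma(k)=m(A\cap\{F>k\})$ and $\beta=\min(\alpha,\sigma(k))$. Each $w_n$ vanishes outside a set of measure at most $\beta$. The Sobolev inequality gives $\|w_n\|_2\le C\|\nabla w_n\|_1\le C\beta^{1/2}\|\nabla w_n\|_2$. Summing the squares,
$$\|W\|_2\le C\beta^{1/2}\|\nabla W\|_2 .$$
Testing the equation with $W$ gives
$$c\|\nabla W\|_2^2\le C\|\nabla W\|_2\|W\|_2+C\|W\|_1 .$$
For small $r_0$ the first term on the right can be absorbed, so $\|\nabla W\|_2^2\le C\|W\|_1$.

Write $\Phi(k)=\|W\|_1$. Since $\|W\|_1\le\sigma^{1/2}\|W\|_2$, we obtain $\Phi\le C\beta\sigma$. We have $\sigma=-\Phi'$ almost everywhere and $\beta\le(\alpha\sigma)^{1/2}$, so
$$\Phi(t)\le C\alpha,\qquad \Phi\le C\alpha^{1/2}(-\Phi')^{3/2}.$$
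Thus $(\Phi^{1/3})'\le-c\alpha^{-1/3}$ while $\Phi>0$, and $\Phi(k)=0$ for $k\ge t+C\alpha^{2/3}$. Applying this also to $-F$,
$$\operatorname*{ess\,osc}_BF\le\operatorname*{osc}_{\partial B}F+C\rho^{4/3}.$$

Finally, $(\operatorname{osc}_{\partial B}F)^2\le C\rho\int_{\partial B}|\nabla F|^2$. Averaging over $\rho\in(r,R)$ with weight $d\rho/\rho$ gives (7.7) for the essential oscillation. The choice $R=\sqrt r$ shows that $F$ has a continuous representative. ∎

By Lemma 7.2, $\|R^\lambda G\|_\infty\le\|G\|_\infty/\lambda$ for $\lambda\ge\lambda_0$. Lemma 7.3 then shows that $R^\lambda$ maps $\{|G|\le1\}$ to a bounded equicontinuous subset of $\mathcal C$. By (7.4) and truncation, $\mathcal C$ is dense in $\mathcal H$.

The next lemma excludes exceptional initial points.

**Lemma 7.4.** *For $f\in\mathcal C$, we have $\lim_{\Lambda\to\infty}\limsup_{\epsilon\to0}\|\Lambda R_\epsilon^\Lambda f-f\|_\infty=0$.*

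*Proof.* Fix $\delta>0$ and put $F=\Lambda R^\Lambda_\epsilon f$, which is continuous. By Lemma 7.2 and (7.4), it suffices to find $\eta>0$, independent of $\Lambda$, such that $\epsilon<\eta$ and $\|F-f\|_{H^1}<\eta$ imply $F\le f+6\delta$. The lower bound follows by changing signs. Suppose, to the contrary, that $F(x_0)>t_0+6\delta$, where $t_0=f(x_0)$.

*Step 1: a path.* Let $U(s)=Q_{s,1}F$. The resolvent equation is
$$U(0,Tx)=F(x)+\Lambda\epsilon^2(F-f)(x).$$
Assume that $F(x_n)\ge F(x_0)$ and $f(x_n)\le t_0+5\delta$. Then $U(0,Tx_n)>F(x_n)+\Lambda\epsilon^2\delta$. The process $U(s,Z_s)$ is a bounded continuous martingale, so with positive probability it stays above this level. Hence there is a continuous path $\gamma_n$ from $Tx_n$ to a point $x_{n+1}$ with
$$U(s,\gamma_n(s))>F(x_n)+\Lambda\epsilon^2\delta,\qquad 0\le s\le 1 .$$
Since $F$ is bounded, the construction reaches a point $x_N$ with $f(x_N)>t_0+5\delta$.

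The paths $T^{-n-1}\gamma_n$, $n<N$, fit together into a continuous path $\gamma$ from $x_0$ to $T^{-N}x_N$. Let $E$ be the compact set of points of $\gamma_0,\dots,\gamma_{N-1}$ at which $f\le t_0+5\delta$. Every point of $\gamma$ at which $f\le t_0+5\delta$ has an iterate in $E$.

*Step 2: the set $E$ has small capacity.* At a point $y=\gamma_n(s)\in E$ we have $U(s,y)-f(y)>\delta$. For small $\eta$ we also have $\|Q_{s,1}f-f\|_\infty<\delta/2$. Hence $Q_{s,1}|F-f|(y)>\delta/2$.

By (7.2), $\sup_sQ_{s,1}|F-f|$ is bounded by a constant times the Hardy–Littlewood maximal function of $|F-f|$. The maximal operator is bounded on $H^1(\mathbb R^2)$ [Kn]. Using a finite atlas, we obtain a lower semicontinuous function that exceeds $\delta/2$ on $E$ and has $H^1$ norm at most $C\eta$. Mollifying and rescaling gives a smooth $\varphi$ with
$$\varphi>1\text{ on }E,\qquad\|\varphi\|_{H^1}\le\vartheta:=C\eta/\delta .$$

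*Step 3: covering $E$ by discs.* By the coarea formula,
$$\int_{1/2}^1\int_{\{\varphi=r\}}(1+|\nabla f|)\,dr\le\vartheta\,(1+\|\nabla f\|_2).$$
For almost every $r$, the set $\{\varphi=r\}$ is a finite union of smooth circles. For almost every $r$, the oscillation of $f$ on each circle is also at most the integral of $|\nabla f|$ over it. This follows by approximating $f$ by smooth functions, uniformly and in $H^1$. So we may choose $r\in(1/2,1)$ such that the total length of the circles and the sum of these oscillations are at most $C_f\vartheta$.

For small $\vartheta$, each circle bounds an open disc $D_i$ of diameter $O(\vartheta)$. These discs are nested or have disjoint closures, and their total area is $O(\vartheta^2)$. The complement of their closures is thus connected and has area close to one. On it $\varphi\ne r$, and so $\varphi<r$ there, because $\|\varphi\|_2\le\vartheta$. Therefore $E\subset\bigcup_iD_i$.

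If $\eta$ is small, then $\operatorname{osc}_{\bar D_i}f<\delta$ for every $i$, and we can choose
$$t\in(t_0+2\delta,\,t_0+3\delta)\setminus\textstyle\bigcup_if(\partial D_i).$$

*Step 4: the contradiction.* Let $\Omega$ be the component of $\{f<t\}$ containing $x_0$, and let $z$ be the last point of $\gamma$ in $\bar\Omega$. Then $f(z)=t$, so $z$ lies in a topological disc $D=T^{-j}D_i$. By invariance, $|f-t|<\delta$ on $\bar D$ and $f\ne t$ on $\partial D$. In particular, neither end of $\gamma$ lies in $\bar D$.

The connected set $\Omega$ meets both $D$ and its complement, so it meets $\partial D$. Since $\partial D$ is connected and avoids the level $t$, it lies in $\Omega$. But $\gamma$ must cross $\partial D$ after $z$, which contradicts the choice of $z$. ∎

*Proof of Theorem 2.1.* (a) First let $\lambda\ge\lambda_0$. Take a sequence $|G_\epsilon|\le1$ converging weakly to $G$. Put $F_\epsilon=R^\lambda_\epsilon G_\epsilon$ and $F=R^\lambda G\in\mathcal C$. Since $F_\epsilon-\Lambda R_\epsilon^\Lambda F_\epsilon=R^\Lambda_\epsilon(G_\epsilon-\lambda F_\epsilon)$,
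$$\|F_\epsilon-F\|_\infty\le\frac2\Lambda+\Lambda\|R_\epsilon^\Lambda(F_\epsilon-F)\|_\infty+\|\Lambda R^\Lambda_\epsilon F-F\|_\infty .$$
The middle term tends to zero with $\epsilon$, by Lemmas 7.1 and 7.2. Letting $\Lambda\to\infty$ and using Lemma 7.4, we get $F_\epsilon\to F$ uniformly. Also $R^\lambda G_\epsilon\to F$ uniformly, by equicontinuity. Every bounded sequence has a weakly convergent subsequence, so $R_\epsilon^\lambda\to R^\lambda$ in norm.

For $\lambda<\lambda_0$, use $R^\lambda_\epsilon=\sum_{k\ge0}(\lambda_0-\lambda)^k(R_\epsilon^{\lambda_0})^{k+1}$. The limit of this series applied to $G$ is the unique bounded solution of $F=R^{\lambda_0}(G+(\lambda_0-\lambda)F)$, which is (2.2).

(b) On $C(\Gamma)$ the operators $R^\lambda$ are positive, satisfy the resolvent identity, and have $\lambda R^\lambda1=1$. By Lemma 7.4, $\Lambda R^\Lambda f\to f$ uniformly for $f$ in the dense set $\mathcal C$. The Hille–Yosida theorem gives a Feller generator $\mathcal L$.

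For $f$ in its domain, put $f_\epsilon=R^1_\epsilon(1-\mathcal L)f$. By (a), $f_\epsilon\to f$ and $\mathcal L_\epsilon f_\epsilon\to\mathcal Lf$ uniformly on $M$. This is the hypothesis under which [EK, Theorems 1.6.5 and 4.2.12] give convergence in law of the projected chains to the Feller process. By (7.2) and $\Psi\circ T=\Psi$, the largest jump of $Y_\epsilon$ on a bounded interval tends to zero in probability. So $Y$ has continuous paths.

(c) Since $\mathcal C$ is dense in $\mathcal H$, we have $R^1(G-\bar G)=0$. Thus $F_\epsilon=R^1_\epsilon(G-\bar G)\to0$ uniformly. Let $N=\lceil t/\epsilon^2\rceil$. Up to a uniformly small error, the normalised sum in (c) equals the martingale
$$M_N=F_\epsilon(X^\epsilon_N)-F_\epsilon(X^\epsilon_0)-\epsilon^2\sum_{n<N}\mathcal L_\epsilon F_\epsilon(X^\epsilon_n).$$
Summing its conditional variances $P_\epsilon(F_\epsilon^2)-(P_\epsilon F_\epsilon)^2$ gives
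$$\mathbf E_xM_N^2\le\|F_\epsilon\|_\infty^2+2N\epsilon^2\|F_\epsilon\|_\infty\|\mathcal L_\epsilon F_\epsilon\|_\infty\to0 .\qquad∎$$

### 7.3. Proofs of Section 3

The domain of $\mathcal L$ is dense in $C(\Gamma)$ and, by (7.4), in $\mathcal H$. Its elements satisfy (7.7).

**Lemma 7.5.** *Assume (A3). If $u$ and $v$ are in the domain of $\mathcal L$, then the image of $\Phi=(u,v):M\to\mathbb R^2$ has Lebesgue measure zero.*

*Proof.* Put $\Theta=1+|\nabla u|^2+|\nabla v|^2$. By (7.7), every small ball $B$ satisfies
$$\operatorname{Leb}\Phi(B)\le\operatorname{osc}_Bu\cdot\operatorname{osc}_Bv\le C\int_{2B}\Theta\,dm .$$
Cover $M$ by balls of radius $r$ whose doubles have bounded overlap. Let $N_r(y)$ be the number of these balls whose image contains $y$. Then $\int N_r\,dy\le C$.

If $\Phi^{-1}(y)$ is infinite, then $N_r(y)\to\infty$ as $r\to0$. By Fatou's lemma, almost every fibre is finite. A finite fibre is invariant, so it consists of periodic points.

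It remains to see that $\Phi(\operatorname{Fix}T^n)$ is null for each $n$. Its measure is at most $C\int\Theta\,dm$, integrated over the $3r$-neighbourhood of the compact null set $\operatorname{Fix}T^n$. This tends to zero with $r$. ∎

*Proof of Theorem 3.1(a).* Up to a null set, $M$ is a countable union of sets on which the Sobolev map $\Phi$ is Lipschitz. The area formula and Lemma 7.5 give $du\wedge dv=0$ for $u,v$ in the domain of $\mathcal L$. The general case follows by density. ∎

*Proof of Theorem 3.1(b).* Consider a finite connected graph in $\Gamma$ with first Betti number $k$. Choose $k$ maps from it to the unit circle that represent a basis of its integral cohomology. Extend them continuously to maps $\Gamma\to\mathbb C$. Approximate these within $1/2$ by maps $\Phi_j$ whose real and imaginary parts lie in the domain of $\mathcal L$. By Lemma 7.5, after adding small constants, we may assume that no $\Phi_j$ vanishes.

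Put $\zeta_j=\Phi_j/|\Phi_j|$. The forms $\omega_j=(2\pi i)^{-1}d\zeta_j/\zeta_j$ on $M$ are closed and square-integrable, and their cohomology classes are integral. We claim that these classes are independent.

Otherwise there are integers $n_j$, not all zero, such that $\prod_j\zeta_j^{n_j}=e^{2\pi iw}$ with $w\in H^1\cap C(M)$. The function $w\circ T-w$ is continuous, integer-valued and of mean zero, so it vanishes. Thus $w\in\mathcal C$ is a function on $\Gamma$. The product is then null-homotopic on the graph, a contradiction.

By (a), $\omega_i\wedge\omega_j=0$. The classes therefore span a $k$-dimensional isotropic subspace of the symplectic space $H^1(M;\mathbb R)$, and $k\le g$.

Choose a finite connected graph $\Gamma_0\subset\Gamma$ with maximal Betti number. A loop not contained in $\Gamma_0$ would allow us to increase this number, since $\Gamma$ is arcwise connected. ∎

For the rest of the proof, assume that $\Gamma$ is not a point. We construct an exhaustion by finite graphs.

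After removing dangling edges from $\Gamma_0$, or moving it if it is a point, we may assume that it contains no leaf of $\Gamma$. Take a dense sequence $(y_n)$ of points that are not leaves. Obtain $\Gamma_n$ from $\Gamma_{n-1}$ by adding an arc from $y_n$, stopped at its first point in $\Gamma_{n-1}$.

By maximality, each component $O$ of $\Gamma\setminus\Gamma_n$ has a single boundary point. Otherwise an arc through $O$ would join two distinct points of $\Gamma_n$. Let $r_n:\Gamma\to\Gamma_n$ fix $\Gamma_n$ and send each such $O$ to its boundary point. Every arc from $y$ to $\Gamma_n$ passes through $r_n(y)$, and nearby points of $\Gamma$ are joined by uniformly small arcs. Hence $r_n$ is continuous and $r_n\to\mathrm{id}$ uniformly.

A point that is not a leaf either lies on a loop or separates $\Gamma$. In both cases it belongs to some $\Gamma_n$. Thus $\bigcup_n\Gamma_n$ is exactly the set of points that are not leaves, and every arc without leaves lies in some $\Gamma_n$.

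**Lemma 7.6.** *Let $u\in C(M)$, and let $A\subset M$ be closed with $u(A)$ finite. If $u$ is locally $H^1$ on $M\setminus A$, with gradient in $L^2(M\setminus A)$, then $u\in H^1$.*

*Proof.* Compose $u$ with $1$-Lipschitz functions that are constant near each point of $u(A)$ and converge to the identity. The compositions are bounded in $H^1$ and converge uniformly to $u$. ∎

*Proof of Theorem 3.1(c).* For $f\in\mathcal C$, let $e_f$ be the left side of (3.1). This measure has no atoms. We have
$$f-f\circ r_n=\sum_O\big(f-f(\partial O)\big)\mathbf 1_O ,$$
where $O$ runs over the components of $\Gamma\setminus\Gamma_n$. Each term is in $\mathcal C$ by Lemma 7.6, and the series converges in $H^1$. Hence $f\circ r_n\in\mathcal C$ and $e_{f\circ r_n}=\mathbf 1_{\Gamma_n}e_f$.

Call an arc $J=[p,q]\subset\Gamma_n$ a *segment* if $J\setminus\{p,q\}$ is open in $\Gamma_n$. Then $O_J=r_n^{-1}(J\setminus\{p,q\})$ is open, with boundary $\{p,q\}$. Lemma 7.6 gives the following gluing rule.

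> Divide $\Gamma_n$ into finitely many segments $J_i$. Let $u\in C(\Gamma_n)$ agree on each $J_i$ with some $f_i\in\mathcal C$. Then $u\circ r_n\in\mathcal C$ and $e_{u\circ r_n}=\sum_i\mathbf 1_{J_i}e_{f_i}$.

Define $\ell(J)$ as the least constant for which
$$(f(q)-f(p))^2\le\ell(J)\,e_f(J)\qquad\text{for all }f\in\mathcal C. \tag{7.8}$$
It is positive, since $\mathcal C$ separates points.

*Finiteness.* Suppose that no finite constant works. Then there are $f_j\in\mathcal C$ with $0\le f_j\le1$, $f_j(p)=0$, $f_j(q)=1$ and $e_{f_j}(J)\to0$. Fix $k\in\mathcal C$ equal to $0$ near $p$ and to $1$ near $q$. Let $w_j=f_j\circ r_n$ on $O_J$, and $w_j=k$ elsewhere.

By Lemma 7.6, the $w_j$ form a bounded sequence in $\mathcal H$. A weak limit $w$ equals $k$ outside $\bar O_J$, and its gradient vanishes on a neighbourhood of $\Psi^{-1}(\bar O_J)$. So $w\in\mathcal C$, and $w$ takes only countably many values on $J$. It is therefore constant on $J$.

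On the other hand, any short arc from $p$ inside $\bar O_J$ contains an initial piece of $J$. Since $p$ is not a leaf, it is a limit of points outside $\bar O_J$, and so $w(p)=0$. Similarly $w(q)=1$, a contradiction.

*Additivity.* Split $J$ at an interior point $z$ into segments with constants $\ell_1$ and $\ell_2$. The Cauchy–Schwarz inequality gives $\ell(J)\le\ell_1+\ell_2$. Gluing almost optimal functions with increments $\ell_1$ and $\ell_2$ gives the reverse inequality.

By continuity of the functions in (7.8), $\ell(J)\le\sup_z\ell([z,q])$. Hence $\ell([p,z])\to0$ as $z\to p$. So $\ell$ defines a finite nonatomic measure on each $\Gamma_n$. These measures are consistent, because (7.8) does not involve $n$, and they define $\ell$ on $\Gamma$.

*The energy.* Applying (7.8) to all segments shows that each $f\in\mathcal C$ is absolutely continuous, with
$$(f')^2\ell\le e_f. \tag{7.9}$$

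Conversely, let $f\in C(\Gamma)$ be absolutely continuous on segments, with $f'\in L^2(\ell)$. Divide $\Gamma_n$ into segments $J_i$ on which $f$ oscillates by less than $1/n$. By (7.8) and truncation, there is $f_i\in\mathcal C$ that agrees with $f$ at the ends of $J_i$, takes values between these two values, and satisfies
$$e_{f_i}(J_i)\le(1+1/n)\int_{J_i}(f')^2\,d\ell .$$
The glued functions converge uniformly to $f$ and are bounded in $H^1$. Hence $f\in\mathcal C$ and $e_f(\Gamma)\le\int(f')^2d\ell$. Together with (7.9), this proves (3.1). ∎

*Proof of Theorem 3.1(d).* Let $J$ be a segment of $\Gamma_n$. By (c), there is $f=f\circ r_n\in\mathcal C$ that maps $J$ onto $[0,\ell(J)]$ by arclength. Put $N=\Psi^{-1}(O_J)$ and $W_t=N\cap\{f=t\}$ for $0<t<\ell(J)$. The sets $W_t$ are compact and invariant. For almost every $t$, the following four statements hold.

1. $W_t$ is a single well, because $\Gamma\setminus\Gamma_n$ has only countably many components.
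2. $W_t$ has finite length, by the coarea formula for continuous Sobolev functions [MSZ].
3. $W_t$ contains no triod, because a surface contains at most countably many disjoint triods [M].
4. $W_t$ separates some component of $N$. Indeed, the images under $f$ of these components are countably many intervals covering $(0,\ell(J))$, and $t$ is interior to one of them.

Fix such a $t$. A continuum of finite length is locally connected. By 2 and 3, each component of $W_t$ is therefore a point, an arc or a Jordan curve. If none were a Jordan curve, the first Čech cohomology of $W_t$ would vanish, and Alexander duality would contradict 4. So some component $\gamma$ is a Jordan curve.

The iterates of $\gamma$ are components of $W_t$. If there were infinitely many, their lengths would tend to zero, and they would bound discs of arbitrarily small area. So would $\gamma$, since $T$ preserves area. This is impossible, and so $\gamma$ is periodic.

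For small $\eta>0$, let $N_\eta$ be the union of the components of $\{|f-t|<\eta\}$ that meet the cycle of $\gamma$. By Lemma 7.6, $(\eta-|f-t|)\mathbf 1_{N_\eta}\in\mathcal C$. This function equals $\eta$ on $\gamma$, hence on the whole well $W_t$. Thus $W_t\subset N_\eta$ for every small $\eta$. A decreasing intersection of continua is a continuum, so each point of $W_t$ lies in a component of $W_t$ that meets the cycle. Therefore $W_t$ is the cycle. ∎

*Proof of Proposition 3.2.* By the KAM theorem, the orbit has arbitrarily small invariant open neighbourhoods $D$, each a finite union of discs, with two properties. The map $T$ is minimal on $\partial D$, and some element of $\mathcal C$ is positive on the orbit and zero outside $D$. The second property shows that the orbit is a well.

Every $f\in\mathcal C$ is constant on $\partial D$, and $(f-f|_{\partial D})\mathbf 1_D\in\mathcal C$ by Lemma 7.6. So the only well that meets both $\bar D$ and $M\setminus D$ is the well of $\partial D$. The sets $\Gamma\setminus\Psi(M\setminus D)$ are thus arbitrarily small neighbourhoods with a single boundary point. An interior point of an arc has no such neighbourhoods. ∎

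### 7.4. Proofs of Section 4

**Lemma 7.7.** *If $f\in\mathcal C$ and $\mathcal E(f,\phi)\le0$ for all nonnegative $\phi\in\mathcal H$, then $f$ is constant.*

*Proof.* Suppose not, and let $k\uparrow\max f$. Put $W=(f-k)^+$ and $A_k=\{k<f<\max f\}$. Since $W$ vanishes on a fixed open set, $\|W\|_4\le C\|\nabla W\|_2$. Testing with $W$ gives
$$\|\nabla W\|_2^2\le C\,m(A_k)^{1/4}\|\nabla W\|_2^2 .$$
As $m(A_k)\to0$, this forces $W=0$ for some $k<\max f$, a contradiction. ∎

*Proof of Theorem 4.1.* The operator $R^1$ is a compact contraction on bounded Borel functions. By Lemma 7.7 its fixed points are constant, so $1$ is an isolated, algebraically simple eigenvalue. Write its spectral projection as $\Pi G=\mu(G)$.

Spectral projections of isolated eigenvalues are continuous in operator norm. The range of $R^\lambda$ lies in $C(\Gamma)$, so (b) follows from Theorem 2.1(a). It also follows that the projections $\Pi_\epsilon G=\mu_\epsilon(G)$ converge in norm to $\Pi$. This is convergence in total variation, and in particular $\mu$ is a probability measure with $\mu\ll m$.

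Next,
$$\chi_\epsilon=(1-R_\epsilon^1+\Pi_\epsilon)^{-1}R_\epsilon^1\big(G-\mu_\epsilon(G)\big).$$
Since $1-R^1+\Pi$ is invertible, $\chi_\epsilon$ converges uniformly. Its limit solves $\chi=R^1(\chi+G-\mu(G))$, which is (4.1). The usual formula
$$\sigma^2_\epsilon(G)=2\epsilon^{-2}\mu_\epsilon(G\chi_\epsilon)-\operatorname{Var}_{\mu_\epsilon}(G)$$
completes (c).

If $G\ge0$ and $\mu(G)=0$, Lemma 7.7 applied to $-\chi$ shows that $\chi$ is constant. Then (4.1) gives $m(G)=0$, so $m\ll\mu$. We have $\mu(G)=\mu(R^1G)=\mu(R^1\bar G)=\mu(\bar G)$, so the density of $\mu$ is a function on $\Gamma$. Finally, if $\operatorname{div}b=0$, taking $\phi=1$ in (2.2) shows that $m$ is invariant under $R^1$, and so $\mu=m$. ∎

The potential $V$ is continuous, by Lemma 7.3 applied to the form $\mathcal D$ with $h=-\operatorname{div}b$.

**Lemma 7.8.** *Assume (A3). Let $f,\phi\in\mathcal C$, with $\phi=0$ on every loop of $\Gamma$. Then $\phi\,df$ is an $L^2$ limit of differentials of functions in $\mathcal C$, and*
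$$\mathcal E(f,\phi)=\int f'\,(\phi'-V'\phi)\,d\ell . \tag{7.10}$$

*Proof.* Since $\phi$ vanishes on loops, $\phi f'$ has a primitive on $\Gamma_n$. Let $\psi_n\in\mathcal C$ be its composition with $r_n$. By (3.1) and polarisation,
$$\|d\psi_n-\phi\,df\|_2^2\le C\int_{\Gamma\setminus\Gamma_n}(\phi f')^2\,d\ell\to0 .$$
Therefore $\int\phi\,b\cdot\nabla f\,dm=\lim_n\mathcal D(V,\psi_n)=\int\phi\,V'f'\,d\ell$, which gives (7.10). ∎

*Proof of Theorem 4.2.* (a) By (7.10), $\mathcal E(f,e^V)=0$ for all $f\in\mathcal C$. By (2.2), the measure $e^Vm$ is then invariant under $R^1$, so it is proportional to $\mu$.

(b) Apply Theorem 4.1(c) to $G=\mathbf 1_B$. We have $\mu(B)<1$, since $\bar B\ne\Gamma$. Optional stopping, first at $\tau\wedge n$, gives $\mathbf E_x\tau\le C\epsilon^{-2}$ and
$$\epsilon^2\big(1-\mu_\epsilon(B)\big)\,\mathbf E_x\tau=\chi_\epsilon(x)-\mathbf E_x\chi_\epsilon(X^\epsilon_\tau).$$
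By (7.2), the probability that some noise step up to time $\tau$ is longer than $\delta$ is at most $o(\epsilon^2)\,\mathbf E_x\tau\to0$. Outside this event, $X^\epsilon_\tau$ is within $\delta$ of $\Psi^{-1}(q)$, because $\partial B=\{q\}$. Hence, uniformly in $x$,
$$\epsilon^2\,\mathbf E_x\tau\to\frac{\chi(x)-\chi(q)}{1-\mu(B)} .$$

Orient $B$ away from $q$. For a point $y\in B$ that is not a leaf, put $\psi_y(w)=\ell([q,y]\cap[q,w])$ on $B$, and $\psi_y=0$ elsewhere. Then $\psi_y\in\mathcal C$ and $\psi_y'=\mathbf 1_{[q,y]}$. Take $\phi=e^V\psi_y$ in (4.1). By (7.10) and Fubini's theorem,
$$\int_{[q,y]}\chi'e^V\,d\ell=(1-\mu(B))\int_{[q,y]}\Big(\int_{B_z}e^Vd\nu\Big)\,\ell(dz).$$
As $y$ is arbitrary, the two integrands agree almost everywhere. Dividing by $e^V$ and integrating gives (4.2). The formula for $V$ follows by taking $\phi=\psi_y$ in its definition. Both formulas extend to leaves by continuity along $[q,y]$. ∎

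### 7.5. Proof of Theorem 5.1

(a) We also write $T$ for the lift to the cylinder. Let $\mathcal V$ be the set of $T$-invariant functions $H=I+u$ with $u\in H^1(\mathbb T^2)$. Their gradients are defined on the torus. We first show that
$$\lim_{\epsilon\to0}D_\epsilon/\epsilon^2=\inf_{H\in\mathcal V}\mathcal D(H,H),\qquad\text{with }\inf\emptyset=\infty. \tag{7.11}$$

Let $u_\epsilon$ be the solution of $(1-P_\epsilon)u_\epsilon=\kappa$ with mean zero, and put $U(s)=I+Q_{s,1}u_\epsilon$. Then $(I+u_\epsilon)(X_n^\epsilon)$ is a martingale with stationary increments. Itô's formula gives
$$D_\epsilon=\epsilon^2\int_0^1\mathcal D(U,U)\,ds .$$
For $H\in\mathcal V$, the function $W=U-H$ on the torus satisfies $W(0)\circ T=W(1)$. Hence
$$0=\|W(1)\|_2^2-\|W(0)\|_2^2=2\epsilon^2\int_0^1\mathcal D(U,U-H)\,ds .$$
By the Cauchy–Schwarz inequality, $D_\epsilon\le\epsilon^2\mathcal D(H,H)$.

Conversely, suppose that $D_\epsilon/\epsilon^2$ is bounded along a sequence. As in Lemma 7.2, a subsequence of $Q_{s,1}u_\epsilon$ converges weakly in $L^2(0,1;H^1)$ to a function $u$ that does not depend on $s$. Moreover $Q_{0,1}u_\epsilon\to u$ in $L^2$ and $u_\epsilon\to u$ in $H^{-1}$. Thus $u=u\circ T+\kappa$, which means that $I+u\in\mathcal V$. Lower semicontinuity completes the proof of (7.11).

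Suppose that $\Gamma$ has no loop. By Lemma 7.8 and density, $\phi\,df$ is exact on the torus for all bounded $\phi,f\in\mathcal H$. If $H\in\mathcal V$, applying this to $\cos2\pi H$ and $\sin2\pi H$ shows that $dH$ is exact. But its class is $[dI]\neq0$. So $\mathcal V=\emptyset$.

Suppose now that $\Gamma_0$ is a loop. Let $\alpha:\Gamma\to\mathbb R/\mathbb Z$ be the normalised arclength on $\Gamma_0$, composed with $r_0$. The class of $d\alpha$ on the torus is nonzero, by the argument used for Theorem 3.1(b). It is invariant under $T$, so it equals $j[dI]$ for some integer $j\ne0$.

Thus $\alpha$ lifts to a function $jH$ on the cylinder, with $H-I\in H^1\cap C(\mathbb T^2)$. The function $j(H\circ T-H)$ is continuous, integer-valued and of mean zero, so $H\in\mathcal V$. Then $e^{2\pi iH}$ is a continuous $j$-th root of $e^{2\pi i\alpha}$ on $\Gamma$, which forces $j=\pm1$. By (3.1),
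$$\mathcal D(H,H)=1/\ell(\Gamma_0),\qquad \mathcal D(H,\phi)=0\quad\text{for all }\phi\in\mathcal C .$$
Since $\mathcal V=H+\mathcal H$, the infimum in (7.11) equals $1/\ell(\Gamma_0)$.

For small $|K|$, the KAM theorem [L, P] gives an annulus as in Section 3, with invariant circles that are graphs over $\theta$. Normalise $\operatorname{Leb}(S\cap[0,y])$ to increase by one across the annulus, and repeat it in each integer translate, keeping it constant in between. This gives an element of $\mathcal V$, so $\Gamma$ has a loop.

(b) The increment $I_n-I_0$ is the sum of $\sum_{j<n}\kappa(X_j^\epsilon)$ and a centred Gaussian variable of variance $n\epsilon^2$. Hence $|\sqrt{2D_\epsilon}-\sigma_\epsilon(\kappa)|\le\epsilon$. Theorem 4.1(c) gives $\epsilon^2D_\epsilon\to\langle\kappa,\chi\rangle$, where $\mathcal D(\chi,\phi)=\langle\kappa,\phi\rangle$ for all $\phi\in\mathcal H$. This number is the stated supremum.

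Consider a nondegenerate elliptic accelerator mode of period $k$ and displacement $j\ne0$. The KAM theorem gives a nonzero $\phi\in\mathcal C$, $\phi\ge0$, supported in a cycle of small discs around it. On these discs, $\sum_{i<n}\kappa\circ T^i=nj/k+O(1)$. By invariance of $\phi$ and $m$,
$$\langle\kappa,\phi\rangle=\frac jk\int\phi\,dm\ne0 .$$
A small multiple of $\phi$, of the appropriate sign, shows that the supremum is positive. ∎
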